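\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
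\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}

\begin{center}
\large\bf On macroscopic fluctuations of free fermions\\ with a random band Hamiltonian
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{8mm}

\begin{center}
\begin{minipage}{0.85\textwidth}\footnotesize
{\bf Abstract.}
We consider non-interacting fermions on a $d$-dimensional torus of side $L$ with $n$ orbitals per site. The one-particle Hamiltonian is a time-independent random band matrix, with general entries and $n\ge L^{1+\epsilon}$ if $d=1$, and with complex Gaussian entries and $n\ge L^{\epsilon}$ if $d\ge2$. We prove a large deviation principle for the outcomes of successive density measurements at diffusive times. The rate function is that of independent symmetric exclusion processes, one for each energy. This derives macroscopic fluctuation theory from a Hamiltonian quantum dynamics. The result follows from the convergence of all mixed moments of macroscopic observables to a process whose past and future are freely independent given the present. We also obtain the entanglement entropy to leading order.
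\end{minipage}
\end{center}

\vspace{5mm}

\section{Introduction}

\subsection{Macroscopic fluctuations of diffusive systems}

In the symmetric simple exclusion process (SSEP), particles jump at random between neighbouring sites, and each site holds at most one particle. On the diffusive scale the density $\varrho$ follows the heat equation. Kipnis, Olla and Varadhan \cite{KOV} found the exponentially small probability of any other evolution. Their rate function is the action associated with
\begin{equation}\label{ham}
\cH(h,\varrho):=\int\Big(\varrho\,\Delta h+\varrho(1-\varrho)|\nabla h|^2\Big)\dd x .
\end{equation}
\emph{Macroscopic fluctuation theory} \cite{MFT} postulates an action of this type for general diffusive systems. It has been proved for many stochastic lattice gases. A basic open problem is to derive it from a Hamiltonian dynamics, where there is no noise to begin with. For the kinetic regime of classical hard spheres, dynamical large deviations were obtained at short times by Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS}.

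For electrons in a disordered metal there is a precise prediction. Lee, Levitov and Yakovets \cite{LLY} computed the counting statistics of the current, and Derrida, Dou\c{c}ot and Roche \cite{DDR} found the same statistics for the SSEP. Field-theoretic arguments \cite{PJSB,GMG} lead to a dynamical theory in which each energy shell fluctuates according to \eqref{ham}.

A finer prediction concerns quantum coherences. The quantum SSEP of Bernard and Jin \cite{BJ} describes fermions whose hopping amplitudes are white noises in time. Its scaling limit is governed by free probability \cite{Biane,HB}, and it contains the large deviations of the classical process \cite{BBBH}. It has been proposed as a universal model of coherent diffusive conductors \cite{Bernard,HB}. Hruza and Jin \cite{HJ} gave numerical evidence for this in the steady state of the three-dimensional Anderson model.

For static disorder, the rigorous results on diffusive scales that we know of concern the mean density. Erd\H{o}s, Salmhofer and Yau \cite{ESY} derived the heat equation for a random Schr\"odinger operator at weak coupling. Large deviations for currents of disordered fermions were studied in \cite{BPR}, at times that do not grow with the volume.

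\subsection{Random band matrices}

Random band matrices are a standard model of a disordered conductor. We use the block version, with $n$ orbitals at each site of the torus $\Z_L^d$ and independent hopping amplitudes between neighbouring sites. Diffusion for band matrices was first proved, on a restricted time scale, by Erd\H{o}s and Knowles \cite{EK}. Yau and Yin \cite{YY} proved delocalization and quantum diffusion for $d=1$ and $n\ge L^{1+\epsilon}$, and Erd\H{o}s and Riabov \cite{ER} extended this to general entries. The range $n\ge L^\epsilon$ was reached in \cite{DYYY2} for $d=2$ and in \cite{DYYY3} for $d\ge3$. Drogin \cite{Drogin} proved localization for a class of one-dimensional models with $n\ll L$.

Quantum diffusion is a statement about products of two resolvents. A large deviation principle for the Fermi gas involves products of every length. The papers \cite{YY,ER,DYYY2,DYYY3} also approximate longer products, by recursively defined sums over trees; for $d\ge3$ the error is controlled in a maximum norm. To our knowledge, the diffusive limit of these products has not been identified in any dimension, and it has not been connected with exclusion processes.

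In the present paper we find this limit in every dimension, throughout the ranges of $n$ just listed; see Theorem \ref{thm:moments}. The limit is characterized by the heat kernel and a free Markov property. We deduce in Theorem \ref{thm:ldp} that density measurements at any finite number of diffusive times obey the large deviations predicted by \eqref{ham}. Corollary \ref{cor:entropy} gives the entanglement entropy. From the band matrix literature we use only the laws for one and two resolvents.

One step of the proof follows a computation of Li and Xu \cite{LX} for generalized Wigner matrices. They derive a self-consistent equation for a product of two resolvents by a cumulant expansion, and invert it only in its stable directions. The single unstable direction is then recovered from an exact identity. For a band matrix all diffusive modes are unstable. We derive a self-consistent equation in the same way and use it only at leading order, where it says that a certain matrix $Q$ has a scalar square; see Lemma \ref{lem:sce}, proved in Section \ref{sec:sce}. In the time domain, this constraint says that the past and the future are freely independent given the present. The unstable directions are then recovered from the exact identity $f(t)g(t)=(fg)(t)$ for Heisenberg observables. The result is a closed differential equation for the generating function, which turns out to be the Hamilton--Jacobi equation of \eqref{ham}. These steps are carried out in Section \ref{sec:proofs}.

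Several ingredients have known antecedents. The constraint on $Q$ is that of the nonlinear $\sigma$-model \cite{Efetov}. The identity \eqref{liberation} is the vanishing of Voiculescu's liberation gradient \cite{Voi}. Proposition \ref{prop:ito} is in the spirit of the free L\'evy theorem of \cite{BCG}, and its equations are a moment version of those found for the quantum SSEP in \cite{HB}.

{\it Notation:} For high-probability bounds we use the notion from \cite{EKY}.
\begin{definition}
For nonnegative random variables $X,Y$ depending on $N$, we write $X\prec Y$ if $\P(X>N^{\delta}Y)\le N^{-p}$ for all fixed $\delta,p>0$ and all large $N$.
\end{definition}
We write $\T^d=\R^d/\Z^d$, and $\int f$ for the integral over $\T^d$. A function on $\Z_L^d$ is regarded as a step function on $\T^d$. The constants $c,C>0$ do not depend on $n$ and $L$. The upper half-plane is $\C^+$.

\section{Main results}

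Fix $d\ge1$ and let $N=nL^d$. Each index $i\in\{1,\dots,N\}$ belongs to a site $[i]\in\Z_L^d$, and each site carries $n$ indices. With $|\cdot|$ the periodic $\ell^1$ distance, put
\[
S_{ab}:=\frac{\mathbf 1(|a-b|\le1)}{2d+1},\qquad s_{ij}:=\frac1nS_{[i][j]} .
\]

\begin{assumption}\label{ass}
The $N\times N$ Hermitian matrix $H$ satisfies the following.
\begin{enumerate}
\item The entries $H_{ij}$, $i\le j$, are independent and centered, with $\E|H_{ij}|^2=s_{ij}$ and $\E|\sqrt nH_{ij}|^p\le C_p$ for every $p$.
\item Either $H$ is real, or for $i\neq j$ the real and imaginary parts of $H_{ij}$ are independent and $\E H_{ij}^2=0$.
\item We have $L\to\infty$. If $d=1$, then $n\ge L^{1+\epsilon}$ for a fixed $\epsilon>0$. If $d\ge2$, then $n=W^d\ge L^\epsilon$ with an integer $W$, and $H$ is complex Gaussian.
\end{enumerate}
\end{assumption}

A function $f$ on $\T^d$ acts on $\C^N$ as the diagonal matrix with entries $f([i]/L)$. Its Heisenberg evolution on the diffusive scale is
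\[
f^N(t):=e^{\ii L^2tH}fe^{-\ii L^2tH}.
\]
The semicircle density and the diffusion constant at energy $E\in(-2,2)$ are
\[
\rho_{sc}(E):=\frac{\sqrt{4-E^2}}{2\pi},\qquad D(E):=\frac{\sqrt{4-E^2}}{2d+1}.
\]

\begin{definition}\label{def:fep}
Let $\cM$ be a von Neumann algebra with a faithful normal tracial state $\varphi$. For each $t\in\R$, let $f\mapsto f(t)$ be a normal unital $*$-homomorphism from $L^\infty(\T^d)$ to $\cM$. Denote by $\cM_{\le t}$ and $\cM_{\ge t}$ the von Neumann algebras generated by the $f(s)$ with $s\le t$ and with $s\ge t$. Define $\Pi_t:\cM\to L^\infty(\T^d)$ by $\int g\,\Pi_t[X]=\varphi(g(t)X)$. We call this family a free exclusion process if the following hold.
\begin{enumerate}
\item[(a)] $\varphi(g(s)f(t))=\int g\,e^{|t-s|\Delta}f$ for all $f,g,s,t$.
\item[(b)] If $Y_1,\dots,Y_r$ belong alternately to $\cM_{\le t}$ and $\cM_{\ge t}$, starting with either one, and $\Pi_t[Y_j]=0$ for all $j$, then $\Pi_t[Y_1\cdots Y_r]=0$.
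\end{enumerate}
\end{definition}

The map $\Pi_t$ is the conditional expectation given the observables at time $t$. Condition (b) says that the past and the future are free with amalgamation over the present.

\begin{theorem}\label{thm:moments}
A free exclusion process exists, and its mixed moments are unique. Let $H$ satisfy Assumption \ref{ass}. Then, for Riemann integrable $f_1,\dots,f_k$, real $t_1,\dots,t_k$ in any order, and bounded uniformly continuous $\chi$,
\begin{equation}\label{moments}
\frac1N\Tr\Big(\chi(H)f_1^N(t_1)\cdots f_k^N(t_k)\Big)\longrightarrow
\int_{-2}^2\chi(E)\,\varphi\Big(f_1\big(D(E)t_1\big)\cdots f_k\big(D(E)t_k\big)\Big)\rho_{sc}(E)\,\dd E
\end{equation}
in probability.
\end{theorem}

We now turn to the Fermi gas. On the fermionic Fock space over $\C^N$, write $\dd\Gamma(A)=\sum_{ij}A_{ij}c_i^*c_j$. The Hamiltonian is $\dd\Gamma(H)$. Fix a Riemann integrable profile $\gamma:\T^d\to[0,1]$. In the initial state $\mathfrak r$, the orbitals are occupied independently with probabilities $\gamma([i]/L)$. The state is pure if $\gamma$ is an indicator function.

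Let $0\le t_1\le\dots\le t_k$, and let $f_1,\dots,f_k$ be real and Riemann integrable. At time $L^2t_j$ we measure $N^{-1}\dd\Gamma(f_j)$ with a Gaussian detector of resolution $\kappa N^{-1/2}$, where $\kappa>0$ is fixed and may be arbitrarily small. Given $H$, the outcomes $y\in\R^k$ have the law
\begin{equation}\label{law}
\mathbf P_H(\dd y):=\Tr\big(K_k\cdots K_1\,\mathfrak r\,K_1\cdots K_k\big)\dd y,\qquad
K_j:=\Big(\frac{N}{2\pi\kappa^2}\Big)^{1/4}\exp\bigg(-\frac{\big(Ny_j-\dd\Gamma(f_j^N(t_j))\big)^2}{4N\kappa^2}\bigg).
\end{equation}
This law includes the effect of each measurement on the later ones.

For comparison, let $\eta_t\in\{0,1\}^{\Z_L^d}$ be the SSEP in which the ends of each edge are exchanged at rate $L^2$. Start it from independent occupations with probabilities $\gamma(a/L)$, and put
\begin{equation}\label{Phi}
\Phi(t_1,\dots,t_k;h_1,\dots,h_k):=\lim_{L\to\infty}\frac1{L^d}\log\E\exp\Big(\sum_{j=1}^k\sum_ah_j(a/L)\,\eta_{t_j}(a)\Big).
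\end{equation}
The limit exists, and is expressed through \eqref{ham} in Section \ref{sec:ssep}.

\begin{theorem}[Macroscopic fluctuation theory]\label{thm:ldp}
Let $H$ satisfy Assumption \ref{ass}. For every $\lambda\in\R^k$, the quantity $N^{-1}\log\int e^{N\lambda\cdot y}\,\mathbf P_H(\dd y)$ converges in probability to
\begin{equation}\label{Lambda}
\Lambda(\lambda):=\frac{\kappa^2|\lambda|^2}2+\int_{-2}^2\Phi\big(D(E)t_1,\dots,D(E)t_k;\lambda_1f_1,\dots,\lambda_kf_k\big)\rho_{sc}(E)\,\dd E .
\end{equation}
Let $\Lambda^*$ be its Legendre transform. For every nonempty Borel set $A\subset\R^k$ and every $\delta>0$, with probability tending to one,
\[
-\inf_{A^\circ}\Lambda^*-\delta\le\frac1N\log\mathbf P_H(A)\le-\inf_{\overline A}\Lambda^*+\delta .
\]
\end{theorem}

\begin{remark}
The first term of \eqref{Lambda} is the detector noise. The second describes independent exclusion processes with diffusion constants $D(E)$, weighted by the density of states. Independent classical particles would give $\varrho$ in place of $\varrho(1-\varrho)$ in \eqref{ham}, with the same mean density.
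\end{remark}

Finally, let $\mathcal S_N(\Omega,t)$ be the von Neumann entropy of the unmeasured state at time $L^2t$, reduced to the orbitals with $[i]/L\in\Omega$. For a pure initial state this is the entanglement entropy of $\Omega$.

\begin{corollary}\label{cor:entropy}
Let $\Omega\subset\T^d$ be Jordan measurable. For each $t\ge0$ there is a unique probability measure $\mu_t$ on $[0,1]$ such that $\int\log(1+(e^\lambda-1)x)\,\mu_t(\dd x)=\Phi(t;\lambda\mathbf 1_\Omega)$ for all real $\lambda$. With $\mathfrak s(x):=-x\log x-(1-x)\log(1-x)$, and under Assumption \ref{ass},
\[
\frac1N\mathcal S_N(\Omega,t)\longrightarrow\int_{-2}^2\Big(\int_0^1\mathfrak s\,\dd\mu_{D(E)t}\Big)\rho_{sc}(E)\,\dd E\qquad\text{in probability.}
\]
\end{corollary}

\begin{remark}
The link between entropy and counting statistics is due to Klich and Levitov \cite{KL}; see \cite{BH} for the quantum SSEP. For $d=1$, our condition on $n$ is the localization threshold up to the factor $L^\epsilon$. For $d\ge2$, the Gaussian assumption is needed only to quote Theorem \ref{thm:input} below. We do not treat interactions or reservoirs.
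\end{remark}

\section{Preliminaries}

This section collects the inputs on band matrices and on the exclusion process.

\subsection{Local laws for one and two resolvents}

Let $G(\zeta):=(H-\zeta)^{-1}$, and let $m_{sc}$ be the Stieltjes transform of $\rho_{sc}$. Denote by $P_a$ the projection onto the orbitals at site $a$. We use the two point functions
\[
T^-_{ab}:=\frac1n\Tr(P_aGP_bG^*),\qquad T^+_{ab}:=\frac1n\Tr(P_aGP_bG).
\]
We need the following weak form of the local semicircle law and of quantum diffusion, at $\Im\zeta$ of order $L^{-2}$.

\begin{theorem}[\cite{YY,ER} for $d=1$, \cite{DYYY2} for $d=2$, \cite{DYYY3} for $d\ge3$]\label{thm:input}
Let $H$ satisfy Assumption \ref{ass}. Fix $E\in(-2,2)$ and $z\in\C^+$. Put $\zeta=E+L^{-2}z$, $G=G(\zeta)$ and $m=m_{sc}(\zeta)$. There is $c>0$ such that, uniformly in the indices,
\begin{equation}\label{local}
|G_{ij}-m\delta_{ij}|\prec N^{-c}
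\end{equation}
and
\begin{equation}\label{qd}
\Big|T^-_{ab}-\Big(\frac{|m|^2}{1-|m|^2S}\Big)_{ab}\Big|+\Big|T^+_{ab}-\Big(\frac{m^2}{1-m^2S}\Big)_{ab}\Big|\prec N^{-c}\,\Upsilon_{ab}.
\end{equation}
Here $\Upsilon_{ab}=L^{2-d}$ if $d\le2$, and $\Upsilon_{ab}=(1+|a-b|)^{2-d}$ if $d\ge3$.
\end{theorem}

The row and column sums of $\Upsilon$ are $O(L^2)$. Hence the two error matrices in \eqref{qd} have operator norm $o(L^2)$ with high probability. This is all that we use from \eqref{qd}.

\subsection{Properties of the variance matrix}

We have $L^2(1-S)=-\Delta_L/(2d+1)$, where $\Delta_L$ is the lattice Laplacian of mesh $1/L$. The equation $m^2+\zeta m+1=0$ gives $|m|^{-2}-1=\Im\zeta/\Im m$. Therefore
\begin{equation}\label{theta}
\frac1{L^2}\,\frac{|m|^2}{1-|m|^2S}=\Big(\frac{\Im z}{\Im m}-\frac{\Delta_L}{2d+1}\Big)^{-1},\qquad
\Big\|\frac{m^2}{1-m^2S}\Big\|\le C .
\end{equation}
For the second bound, note that $m\to-E/2+\ii\pi\rho_{sc}(E)$. Thus $m^2$ tends to a point of the unit circle other than $1$, while the spectrum of $S$ lies in $[-1+\frac2{2d+1},1]$.

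\subsection{The exclusion process}\label{sec:ssep}

Suppose first that $\gamma$ and the $h_j$ are continuous and that $0<\gamma<1$. For a weakly continuous path of profiles $\varrho_u:\T^d\to[0,1]$, put
\[
I_{[s,t]}(\varrho):=\sup_g\Big\{\int g_t\varrho_t-\int g_s\varrho_s-\int_s^t\Big(\int\varrho_u\,\partial_ug_u+\cH(g_u,\varrho_u)\Big)\dd u\Big\},
\]
where $g$ ranges over smooth real functions on $[s,t]\times\T^d$. This cost is nonnegative and additive over time intervals. Let $I_0(\varrho_0)$ be the integrated Bernoulli relative entropy of $\varrho_0$ with respect to $\gamma$. By \cite{KOV} and \cite[Chapter 10]{KipLan}, the empirical density of the SSEP satisfies a large deviation principle with speed $L^d$ and good rate function $I_0+I_{[0,t_k]}$. Varadhan's lemma gives
\begin{equation}\label{var}
\Phi(t_1,\dots,t_k;h_1,\dots,h_k)=\max_\varrho\Big\{\sum_j\int h_j\varrho_{t_j}-I_0(\varrho_0)-I_{[0,t_k]}(\varrho)\Big\}.
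\end{equation}

If the exchanges are kept fixed, changing one initial occupation changes the exponent in \eqref{Phi} by at most $\sum_j\|h_j\|_\infty$. So, for bounded $h_j$, the expression under the limit in \eqref{Phi} is Lipschitz in $\gamma$ and in the $h_j$ for the normalized $\ell^1$ norm, uniformly in $L$. It follows that $\Phi$ exists for Riemann integrable data, and that it is continuous under their bounded $L^1$ convergence.

We will identify $\Phi$ by a differential equation. Let $\mathcal U:=\{h\in C(\T^d;\C):\|\Im h\|_\infty<\pi/2\}$. Call a family $(F_t)_{t\ge s}$ of holomorphic functions on $\mathcal U$ a \emph{regular solution} if the following two properties hold on some ball around $h=0$. First, the derivative of $F_t$ at $h$ is integration against a function $F_t'(h)$, and $\|F_t'(h)\|_\infty\le C$. Second, for smooth real $h$, the map $t\mapsto F_t(h)$ is Lipschitz and
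\begin{equation}\label{HJ}
\partial_tF_t(h)=\cH\big(h,F_t'(h)\big)\qquad\text{for almost every }t .
\end{equation}

\begin{lemma}\label{lem:HJ}
A regular solution is determined by $F_s$. Suppose that $\gamma$ and the real functions $h_1,\dots,h_{k-1}$ are continuous, with $0<\gamma<1$. Then $\Phi_t(h):=\Phi(t_1,\dots,t_{k-1},t;h_1,\dots,h_{k-1},h)$ extends to a regular solution for $t\ge t_{k-1}$, where $t_0:=0$.
\end{lemma}

\begin{proof}
Expand $F_t(h)=\sum_rF_t^{(r)}(h,\dots,h)$ in symmetric multilinear forms. The part of \eqref{HJ} of degree $r$ reads
\[
\partial_tF_t^{(r)}(h,\dots,h)=rF_t^{(r)}(\Delta h,h,\dots,h)+\big(\text{terms determined by }F_t^{(1)},\dots,F_t^{(r-1)}\big).
\]
After polarization and evaluation on Fourier modes, this is a scalar linear differential equation. By induction on $r$, it determines all Taylor coefficients, and hence $F_t$.

We turn to $\Phi_t$. Let $p((x_a)_a)$ be the generating polynomial of the law of $\eta_t$, tilted by the first $k-1$ terms in the exponent of \eqref{Phi}. Product measures are strongly Rayleigh, and this property is preserved by external fields and by the SSEP \cite{BBL}. Hence the homogenization of $p$ has no zeros in a product of upper half-planes \cite[Section 4]{BBL}. Multiplying all its variables by $\ii$, we see that $p\ne0$ whenever all $\Re x_a>0$. Since $p$ is affine in each variable, $|x_a\partial_a\log p|\le|x_a|/\Re x_a$ on this set. Take $x_a=e^{h(a/L)}$. By Vitali's theorem, $\Phi_t$ extends holomorphically to $\mathcal U$, and $\|\Phi_t'(h)\|_\infty\le1/\cos\|\Im h\|_\infty$.

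Now let $h$ be smooth and real, and let $\varrho$ be a maximizer in \eqref{var} for $\Phi_t(h)$. Its final value is a subgradient of $\Phi_t$ at $h$, so $\varrho_t=\Phi_t'(h)$. Restrict the path to $[0,u]$, where $t_{k-1}\le u<t$, and take $g=h$ in $I_{[u,t]}$. This gives
\begin{equation}\label{left}
\Phi_t(h)-\Phi_u(h)\le\int_u^t\cH(h,\varrho_v)\,\dd v .
\end{equation}
Next, continue the path beyond $t$ by solving $\partial_v\varrho=\Delta\varrho-2\nabla\cdot(\varrho(1-\varrho)\nabla h)$. The solution stays in $[0,1]$ and is continuous in $L^2$. Along it, the supremum defining the cost is attained at $g=h$. Thus
\begin{equation}\label{right}
\Phi_{t+\delta}(h)-\Phi_t(h)\ge\int_t^{t+\delta}\cH(h,\varrho_v)\,\dd v .
\end{equation}
These two bounds show that $\Phi_t(h)$ is Lipschitz in $t$. The concave functional $\cH(h,\cdot)$ is weakly upper semicontinuous. At a point of differentiability, \eqref{left} therefore gives $\partial_t\Phi_t(h)\le\cH(h,\varrho_t)$, and \eqref{right} gives the reverse inequality.
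\end{proof}

\section{Proof of Theorems \ref{thm:moments} and \ref{thm:ldp}}\label{sec:proofs}

The theorems follow from two propositions. The first shows that Definition \ref{def:fep} determines the dynamics.

\begin{proposition}\label{prop:ito}
In a free exclusion process, let $X_1,\dots,X_r\in\cM_{\le s}$, and let $f_1,\dots,f_r$ be smooth. Then $\varphi(X_1f_1(t)\cdots X_rf_r(t))$ is Lipschitz in $t\ge s$, with right derivative
\begin{equation}\label{ito}
\sum_{i=1}^r\varphi\big(X_1f_1(t)\cdots X_i(\Delta f_i)(t)\cdots X_rf_r(t)\big)+2\sum_{i<j}\int\nabla f_i\cdot\nabla f_j\;\Pi_t[Y_{ij}]\,\Pi_t[Y_{ji}].
\end{equation}
Here $Y_{ij}:=X_{i+1}f_{i+1}(t)\cdots f_{j-1}(t)X_j$, with indices read cyclically. All free exclusion processes have the same mixed moments.
\end{proposition}

The second concerns an energy window of width $L^{-2}$. For fixed $E\in(-2,2)$, put
\[
\omega:=L^2(H-E),\qquad\tau_N(Y):=\frac{L^2}{N\rho_{sc}(E)}\Tr Y .
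\]

\begin{proposition}\label{prop:shell}
A free exclusion process exists. Let $H$ satisfy Assumption \ref{ass}, and fix $E\in(-2,2)$. For continuous $f_j$ and real $t_j$, in probability,
\[
\tau_N\Big(\frac1{\pi(1+\omega^2)}\,f_1^N(t_1)\cdots f_k^N(t_k)\Big)\longrightarrow\varphi\Big(f_1\big(D(E)t_1\big)\cdots f_k\big(D(E)t_k\big)\Big).
\]
\end{proposition}

We first deduce the results of Section 2 from these propositions.

\begin{proof}[Proof of Theorem \ref{thm:moments}]
By approximation in $L^2$ with bounded sup norms, we may take the $f_j$ continuous. Let $X^N$ be the product of the $f_j^N(t_j)$. For $E\in\R$, define
\[
p_N(E):=\frac{L^2}{\pi N}\Tr\frac1{1+\omega^2},\qquad q_N(E):=\frac{L^2}{\pi N}\Tr\Big(\frac1{1+\omega^2}X^N\Big).
\]
Then $\int p_N\,\dd E=1$ and $|q_N|\le Cp_N$. By \eqref{local}, $p_N(E)\to\rho_{sc}(E)$ in probability for each $E\in(-2,2)$. Scheff\'e's lemma gives convergence in $L^1(\dd E\otimes\P)$, with $\rho_{sc}$ extended by zero. By Proposition \ref{prop:shell} and generalized dominated convergence, $\int\chi q_N\,\dd E$ tends to the right side of \eqref{moments}. Finally, $\int\chi q_N\,\dd E=N^{-1}\Tr(\chi_L(H)X^N)$, where the Poisson smoothing $\chi_L$ converges uniformly to $\chi$.
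\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ldp} and Corollary \ref{cor:entropy}]
In a free exclusion process, let $w_1,\dots,w_k$ be complex Riemann integrable functions. Put $h_j:=2\Re w_j$ and $B_j:=e^{w_j}(t_j)\cdots e^{w_1}(t_1)$, with $B_0:=1$. We write $\gamma$ for the operator $\gamma(0)$. We claim that
\begin{equation}\label{claim}
\varphi\Big(\log\big(1-\gamma+\gamma^{1/2}B_k^*B_k\gamma^{1/2}\big)\Big)=\Phi(t_1,\dots,t_k;h_1,\dots,h_k).
\end{equation}
The operator under the logarithm is bounded above and below by $\exp(\pm\sum_j\|h_j\|_\infty)$. Both sides are thus continuous under bounded $L^1$ convergence of the data. We may assume that the data are continuous and that $0<\gamma<1$.

Denote the left side of \eqref{claim} by $F_t(h)$, as a function of $t=t_k$ and $h=h_k$. Put
\[
A:=1-\gamma+\gamma^{1/2}B_{k-1}^*B_{k-1}\gamma^{1/2},\qquad U:=B_{k-1}\gamma^{1/2}A^{-1/2},\qquad X:=UU^*,\qquad u:=e^h-1 .
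\]
Then $\|U\|\le1$ and $X\in\cM_{\le t_{k-1}}$. The Fuglede--Kadison determinant is multiplicative, so
\[
F_t(h)=\varphi(\log A)+\varphi\big(\log(1+U^*u(t)U)\big).
\]
For $h\in\mathcal U$, the real part of $1+U^*u(t)U$ is strictly positive. Hence $F_t$ extends holomorphically to $\mathcal U$. For small $h$ we have
\[
F_t(h)=\varphi(\log A)+\sum_{r\ge1}\frac{(-1)^{r+1}}r\varphi\big((Xu(t))^r\big),\qquad
F_t'(h)=e^ha,\quad a:=\Pi_t\big[(1+Xu(t))^{-1}X\big].
\]
Apply Proposition \ref{prop:ito} to each term; the differentiated series converges geometrically. With $a_l:=\Pi_t[(Xu(t))^{l-1}X]$, the second sum in \eqref{ito} equals $r\sum_{l=1}^{r-1}\int|\nabla u|^2a_la_{r-l}$. Since $a=\sum_l(-1)^{l-1}a_l$, we obtain for small smooth real $h$ that
\[
\partial_tF_t(h)=\int\big(a\,\Delta u-a^2|\nabla u|^2\big)=\int\Big(e^ha\,\big(\Delta h+|\nabla h|^2\big)-(e^ha)^2|\nabla h|^2\Big)=\cH\big(h,F_t'(h)\big).
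\]
So $F$ is a regular solution. At $t=t_{k-1}$, both sides of \eqref{claim} reduce to the case of $k-1$ times, with $h_{k-1}$ replaced by $h_{k-1}+h$. For $k=1$ and $t=0$, both equal $\int\log(1-\gamma+\gamma e^h)$. Lemma \ref{lem:HJ} and induction on $k$ prove \eqref{claim}.

We now compute the Laplace transform of \eqref{law}. For real $a,b$, a Gaussian integration gives
\[
\Big(\frac N{2\pi\kappa^2}\Big)^{1/2}\int_\R e^{N\lambda y}\exp\Big(-\frac{(Ny-a)^2+(Ny-b)^2}{4N\kappa^2}\Big)\dd y
=e^{N\kappa^2\lambda^2/2}\,\E_\theta\big[e^{(\lambda/2+\ii\theta)a}e^{(\lambda/2-\ii\theta)b}\big],
\]
where $\theta$ is a centered Gaussian of variance $1/(4N\kappa^2)$. Apply this to each measurement, with independent $\theta_1,\dots,\theta_k$. The multiplicative second quantization $\Gamma$ satisfies $e^{\dd\Gamma(A)}=\Gamma(e^A)$ and $\Tr(\mathfrak r\,\Gamma(A))=\det(1-\gamma+\gamma A)$. Hence
\begin{equation}\label{laplace}
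\int e^{N\lambda\cdot y}\,\mathbf P_H(\dd y)=e^{N\kappa^2|\lambda|^2/2}\,\E_\theta\det\big(1-\gamma+\gamma^{1/2}(B_k^N)^*B_k^N\gamma^{1/2}\big).
\end{equation}
Here $B_k^N$ is the matrix version of $B_k$, with $w_j=(\lambda_j/2+\ii\theta_j)f_j$.

The determinant is positive. The function $N^{-1}\log\det$ is bounded and Lipschitz in $\theta\in\R^k$, uniformly in $N$ and $H$. By Theorem \ref{thm:moments}, polynomial approximation of the logarithm, and \eqref{claim}, it converges in probability to the integral in \eqref{Lambda}. The convergence is locally uniform in $\theta$, and the limit does not depend on $\theta$. The event $|\theta|>K$ has probability at most $Ce^{-cNK^2}$, so it is negligible in \eqref{laplace} for large $K$. This proves the first assertion of Theorem \ref{thm:ldp}.

By \eqref{claim}, $\Lambda$ is finite and smooth. Using convexity, every subsequence has a further subsequence along which the convergence to $\Lambda$ holds almost surely for all $\lambda$. The G\"artner--Ellis theorem gives the large deviation bounds along it. They therefore hold in probability.

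For the corollary, let $\mu_t$ be the spectral law of $\gamma^{1/2}\mathbf 1_\Omega(t)\gamma^{1/2}$ under $\varphi$. It has the stated transform by \eqref{claim}, and the transform determines its moments. The reduced state is quasi-free with kernel $\mathbf 1_\Omega\gamma^N(-t)\mathbf 1_\Omega$. So its entropy is $\Tr\mathfrak s(\gamma^{1/2}\mathbf 1_\Omega^N(t)\gamma^{1/2})$. Approximate $\mathfrak s$ by polynomials and apply Theorem \ref{thm:moments}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ito}]
Shift time so that $t=0$. We write $f$ for $f(0)$ and $\Pi$ for $\Pi_0$. In this proof $\|\cdot\|_p$ is the $L^p(\varphi)$ norm. We first show that, for Lipschitz functions $f,a$ and small $\delta>0$,
\begin{equation}\label{locality}
\|f(\delta)-f\|_3\le C\delta^{2/5},\qquad\|[f(\delta),a]\|_2\le C\delta^{4/5}.
\end{equation}

Divide $\T^d$ into cubes with centers $x_\alpha$ and side $\ell$ of order $\delta^{2/5}$. Let $p_\alpha$, $p_\alpha'$ and $p_\alpha''$ be the indicators of the concentric cubes of sides $\ell$, $3\ell$ and $5\ell$. By (a) and the Gaussian tail of the heat kernel,
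\[
\|(1-p_\alpha'(\delta))p_\alpha\|_2+\|(1-p_\alpha'')p_\alpha'(\delta)\|_2\le Ce^{-c\delta^{-1/5}}.
\]
These operators have norm at most one, so a bound of the same form holds in $\|\cdot\|_3$. We write $\approx$ for equality up to such errors. They can be summed over $\alpha$.

Put $F_\alpha:=f(\delta)-f(x_\alpha)1$ and $A_\alpha:=a-a(x_\alpha)1$, where $f(x_\alpha)$ and $a(x_\alpha)$ are the values at $x_\alpha$. Up to an operator of norm $O(\ell)$, the difference $f(\delta)-f$ equals
\[
\sum_\alpha F_\alpha p_\alpha\approx J:=\sum_\alpha F_\alpha p_\alpha'(\delta)p_\alpha .
\]
The $p_\alpha$ are orthogonal, and $\|F_\alpha p_\alpha'(\delta)\|\le C\ell$. Hence $JJ^*\le C\ell^2\sum_\alpha p_\alpha'(\delta)\le C\ell^2$. This proves the first bound in \eqref{locality}. For the second, $\|[f(\delta),a]\|_2^2=\sum_\alpha\|[F_\alpha,A_\alpha]p_\alpha\|_2^2$, and
\[
F_\alpha A_\alpha p_\alpha\approx\big(F_\alpha p_\alpha'(\delta)\big)\big(A_\alpha p_\alpha\big),\qquad
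A_\alpha F_\alpha p_\alpha\approx\big(A_\alpha p_\alpha''\big)\big(p_\alpha'(\delta)F_\alpha\big)p_\alpha .
\]
Both right sides have $L^2$ norm at most $C\ell^2\|p_\alpha\|_2$. This proves \eqref{locality}.

Now write $f_i(\delta)=e^{\delta\Delta}f_i+\xi_i$. Then $\xi_i\in\cM_{\ge0}$, and $\Pi[\xi_i]=0$ by (a). Since $f_i(\delta)f_j(\delta)=(f_if_j)(\delta)$, property (a) also gives
\begin{equation}\label{carre}
\Pi[\xi_i\xi_j]=e^{\delta\Delta}(f_if_j)-(e^{\delta\Delta}f_i)(e^{\delta\Delta}f_j)=2\delta\,\nabla f_i\cdot\nabla f_j+O(\delta^2)
\end{equation}
uniformly on $\T^d$. In the same way, $\Pi[\xi_i^*\xi_i]\le C\delta$.

Expand $\varphi(X_1f_1(\delta)\cdots X_rf_r(\delta))$ in the $\xi_i$. The term without $\xi$ equals the value at time $0$, plus $\delta$ times the first sum in \eqref{ito}, plus $O(\delta^2)$. Terms with one $\xi$ vanish by (b). Terms with three or more are $O(\delta^{6/5})$, by \eqref{locality} and H\"older's inequality. Up to $O(\delta^2)$, a term with two factors $\xi$ equals $\varphi(\xi_iY_{ij}\xi_jY_{ji})$. Centering $Y_{ij}$ and $Y_{ji}$ and using (b), we get
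\[
\varphi(\xi_iY_{ij}\xi_jY_{ji})=\varphi(\xi_i\,a\,\xi_j\,b),\qquad a:=\Pi[Y_{ij}],\quad b:=\Pi[Y_{ji}].
\]
By Cauchy--Schwarz, the bilinear forms $\delta^{-1}\varphi(\xi_ia\xi_jb)$ are bounded by $C\|a\|_2\|b\|_2$. If $a$ is Lipschitz and $b$ is bounded, \eqref{locality} and \eqref{carre} give
\[
\varphi(\xi_ia\xi_jb)=\varphi(a\xi_i\xi_jb)+O(\delta^{4/5+1/2})=2\delta\int ab\,\nabla f_i\cdot\nabla f_j+o(\delta).
\]
By density, the last expression is valid for all bounded $a,b$. This proves \eqref{ito}. By (a), $t\mapsto f(t)$ is continuous in $L^2(\varphi)$. So the moment is continuous with bounded right derivative, and hence Lipschitz.

For uniqueness, rotate a mixed moment into the form $\varphi(X_1f_1(t)\cdots X_rf_r(t))$. Here $t$ is its latest time, and the $X_i$ are words in the other times, the latest of which is $s$. It suffices to treat Fourier modes $f_i$. Then \eqref{ito} is a scalar linear differential equation. Its initial value at $t=s$ involves fewer distinct times. Its source is determined by moments with fewer than $r$ factors at time $t$. Moments at a single time are integrals, so a double induction completes the proof.
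\end{proof}

To prove Proposition \ref{prop:shell}, we need a self-consistent equation for products of resolvents. We encode them in the resolvent of a larger matrix. Fix $q\ge1$ and $z_1,\dots,z_q\in\C\setminus\R$. Let $V:\T^d\to\C^{q\times q}$ be continuous, with $\sup\|V\|\le\frac12\min_\alpha|\Im z_\alpha|$. Put $Z:=\mathrm{diag}(z_\alpha)+V$, and define on $\C^N\otimes\C^q$
\begin{equation}\label{calG}
\cG:=\big(H\otimes1-E-L^{-2}Z\big)^{-1},\qquad M_a:=\frac1n\sum_{[i]=a}\cG_{ii}.
\end{equation}
The entries $\cG_{ij}$ and the averages $M_a$ are $q\times q$ matrices. The next lemma is proved in Section \ref{sec:sce}.

\begin{lemma}\label{lem:sce}
For every continuous $f$, the matrix
\begin{equation}\label{calP}
\cP:=\frac1{L^d}\sum_af(a/L)\Big(1+\big(E+L^{-2}Z(a/L)+(SM)_a\big)M_a\Big)
\end{equation}
satisfies $\E\|\cP\|^2\le C(L^2/N+N^{-c})$. In particular, $\cP\to0$ in probability.
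\end{lemma}

\begin{remark}
The stability operator of this equation has eigenvalues of order $L^{-2}$, and the error bound may be much larger than that. We will not invert this operator.
\end{remark}

\begin{proof}[Proof of Proposition \ref{prop:shell}]
Write $\rho:=\rho_{sc}(E)$, $D:=D(E)$ and $R(z):=(\omega-z)^{-1}=L^{-2}G(E+L^{-2}z)$. Define
\[
\cE_N[Y](a):=\frac{L^2}{n\rho}\Tr(P_aY),\qquad\|Y\|_2:=\tau_N(Y^*Y)^{1/2},
\]
so that $\tau_N(gY)=\int g\,\cE_N[Y]$ for a function $g$ on $\Z_L^d$.

Every subsequence has a further subsequence along which the conclusions of Theorem \ref{thm:input} and Lemma \ref{lem:sce} hold almost surely, for countable dense sets of the data $z,z_\alpha,V,f$. Fix such a realization. We show that each of its subsequences has a further one along which the moments converge to those of a free exclusion process run at speed $D$. This proves existence. By the uniqueness in Proposition \ref{prop:ito}, it also proves the convergence.

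\smallskip\noindent\emph{Step 1: compactness in space.}
By \eqref{local}, $\cE_N[\Im R(z)]\to\pi$ uniformly on $\Z_L^d$, for a dense set of $z\in\C^+$. Uniqueness of the Herglotz representation implies that
\begin{equation}\label{lebesgue}
\cE_N[\psi(\omega)]\to\int_\R\psi\,\dd x\quad\text{uniformly, for continuous }\psi=O(x^{-2}).
\end{equation}
A \emph{monomial} is a product $Y=\psi_0(\omega)f_1\psi_1(\omega)\cdots f_k\psi_k(\omega)$ with $k\ge1$, in which all functions are bounded and continuous, and $\psi_0,\psi_k=O(|x|^{-1})$. We call $\psi_1,\dots,\psi_{k-1}$ its inner functions. Cauchy--Schwarz and \eqref{lebesgue} give
\begin{equation}\label{CS}
\limsup_N\|\cE_N[Y]\|_\infty\le\|\psi_0\|_{L^2(\R)}\|\psi_k\|_{L^2(\R)}\prod_{j=1}^k\|f_j\|_\infty\prod_{j=1}^{k-1}\|\psi_j\|_\infty .
\end{equation}

We claim that the sequence $\cE_N[Y]$ is precompact in $L^2(\T^d)$. By \eqref{CS}, we may take $\psi_0$ and $\psi_k$ compactly supported. With $R:=R(\ii)$, we then have $Y=|R|Y'|R|$, where $\|Y'\|_2\le C$. Since $|R|^2=\Im R$, every function $g$ on $\Z_L^d$ satisfies
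\[
\Big|\int g\,\cE_N[Y]\Big|^2\le C\tau_N\big(\Im R\,\bar g\,\Im R\,g\big)\le C\int\bar g\,(1-\Delta_L)^{-1}g+o(1)\int|g|^2 .
\]
In the second step we wrote $\Im R=(R-R^*)/2\ii$, and used \eqref{qd} and \eqref{theta}. The $o(1)$ is uniform in $g$. So the part of $\cE_N[Y]$ with wave numbers above $K$ has $L^2$ norm at most $C/K+o(1)$. This proves the claim.

By \eqref{CS} and a diagonal argument, we pass to a subsequence along which $\cE_N[Y]$ converges in $L^2(\T^d)$ for every monomial whose inner functions vanish at infinity. Denote the limit by $\cE[Y]$. We write $\tau$ for the limit of $\tau_N$ whenever it exists.

\smallskip\noindent\emph{Step 2: the constraint.}
Put $\mathbf R:=\mathrm{diag}(R(z_\alpha))$ and $\sigma_\alpha:=\mathrm{sgn}\,\Im z_\alpha$. The series $\cG=L^2\sum_{r\ge0}(\mathbf RV)^r\mathbf R$ converges, and $\|\cE_N[(\mathbf RV)^r\mathbf R]\|_\infty\le C2^{-r}$ for $r\ge1$. By \eqref{local} and Step 1, $M$ converges boundedly and in $L^2$ to $-E/2+\rho Q$, where
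\[
Q:=\ii\pi\,\mathrm{diag}(\sigma_\alpha)+\sum_{r\ge1}\cE\big[(\mathbf RV)^r\mathbf R\big].
\]
Since the convergence is strong, $SM$ has the same limit, and we may pass to the limit in \eqref{calP}. As $1-E^2/4=\pi^2\rho^2$, we obtain
\begin{equation}\label{Q}
Q^2=-\pi^2\qquad\text{almost everywhere on }\T^d .
\end{equation}
By \eqref{CS}, this extends from the countable set of data to all admissible $z_\alpha$ and $V$.

We use \eqref{Q} in two ways. Let $e_{\alpha\beta}$ denote the matrix units. First take the indices $0,\dots,k$ and $V=\vartheta\sum_{j=1}^kf_je_{j-1,j}$, with a small scalar $\vartheta$. Put $C_{ij}:=\cE[R(z_i)f_{i+1}R(z_{i+1})\cdots f_jR(z_j)]$ for $i<j$. The $(0,k)$ entry of \eqref{Q} is
\begin{equation}\label{chain}
\ii\pi(\sigma_0+\sigma_k)\,C_{0k}+\sum_{j=1}^{k-1}C_{0j}C_{jk}=0 .
\end{equation}

Second, take the indices $1,\dots,k$ modulo $k\ge2$ and $V=\vartheta\sum_jf_je_{j,j+1}$. By \eqref{Q}, the trace of the matrix $Q$ lies in $\ii\pi\Z$. It therefore does not depend on $\vartheta$ when $\vartheta$ is small. Integrate the trace over $\T^d$ and take the coefficient of $\vartheta^k$. Since $\partial_zR(z)=R(z)^2$, we get
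\begin{equation}\label{shift}
\sum_{j=1}^k\partial_{z_j}\,\tau\big(R(z_1)f_1\cdots R(z_k)f_k\big)=0 .
\end{equation}
Thus these traces are invariant under a common real shift of the $z_j$.

\smallskip\noindent\emph{Step 3: compactness in energy.}
For $z,w\in\C^+$ and continuous $f,g$, we claim that
\begin{equation}\label{two}
\tau\big(gR(z)fR(\bar w)\big)=2\pi\int g\,\big(-\ii(z-\bar w)-D\Delta\big)^{-1}f,\qquad\tau\big(gR(z)fR(w)\big)=0 .
\end{equation}
For $z=w$, the first formula follows from \eqref{qd} and \eqref{theta}, because $D=2\pi\rho/(2d+1)$. Both sides are holomorphic in $z$ and antiholomorphic in $w$, so it holds in general. The second formula is \eqref{chain} with $k=1$.

We have $\mathbf 1(|\omega|>K)\le2(1-K\,\Im R(\ii K))$. Hence \eqref{two} gives
\[
\limsup_N\big\|\mathbf 1(|\omega|>K)fR(\ii)\big\|_2^2\le2\pi\int\bar f\,\Big(1-\frac K{1+K-D\Delta}\Big)f,
\]
which tends to zero as $K\to\infty$. The same holds with $R(\ii)$ replaced by $\psi(\omega)$, for any bounded $\psi=O(|x|^{-1})$.

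Consider a monomial whose inner functions are bounded by one. Working from right to left, we can multiply $\psi_{k-1},\dots,\psi_1$ in turn by compactly supported cutoffs. By the last estimate, this changes $\tau_N(Y)$ by an arbitrarily small amount for large $N$, uniformly in the inner functions. Therefore $\tau(Y)$ exists for every monomial. Moreover, it is continuous under bounded, locally uniform convergence of the inner functions.

\smallskip\noindent\emph{Step 4: the limiting trace.}
The functions $(x-z)^{-1}$ span a dense subspace of both $C_0(\R)$ and $L^2(\R)$. By \eqref{shift}, \eqref{CS} and Step 3, $\tau(Y)$ is unchanged when all the $\psi_j$ are translated by the same amount.

Let $X=f_1(t_1)\cdots f_k(t_k)$ be a formal word, and let $X^N$ be the corresponding matrix. Note that $f^N(t)=e^{\ii t\omega}fe^{-\ii t\omega}$. So the functional $\psi\mapsto\tau(\psi(\omega)X^N)$ is defined and translation invariant on continuous $\psi=O(x^{-2})$. It is bounded by $C\|\psi\|_{L^1}$. Hence there is a number $\varphi(X)$ such that
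\begin{equation}\label{state}
\tau\big(\psi(\omega)X^N\big)=\varphi(X)\int_\R\psi\,\dd x .
\end{equation}
Taking $\psi\ge0$, we see that $\varphi$ is a state on the free product of copies of $C(\T^d)$ indexed by time. It is continuous in the $t_j$ and invariant under time shifts.

To see that $\varphi$ is tracial, take $\psi(\omega)=U_K^*U_K$ with $U_K:=(K/\pi)^{1/2}R(\ii K)$. Then $\|U_K\|_2\to1$, and \eqref{two} gives, for real $f$,
\[
\lim_N\big\|[U_K,f^N(t)]\big\|_2^2=2\int f\,\Big(1-\frac{2K}{2K-D\Delta}\Big)f .
\]
This tends to zero as $K\to\infty$, while the value $\varphi$ in \eqref{state} does not depend on $K$. Thus $\varphi([f(t),X])=0$.

Let $\cM$ be the von Neumann algebra of the GNS representation of $\varphi$. By \eqref{lebesgue}, $\varphi(f(t))=\int f$. So each map $f\mapsto f(t)$ extends to $L^\infty(\T^d)$. Put $\Pi:=\Pi_0$.

\smallskip\noindent\emph{Step 5: the time domain.}
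With $\sigma=\mathrm{sgn}\,\Im z$, we have
\[
R(z)=\int_\R r_z(u)e^{\ii u\omega}\,\dd u,\qquad r_z(u):=\ii\sigma\,\mathbf 1(\sigma u<0)\,e^{-\ii uz}.
\]
We claim that, with $t_0=t_{k+1}=0$,
\begin{equation}\label{rep}
C_{0k}=2\pi\int_{\R^k}\prod_{j=0}^kr_{z_j}(t_{j+1}-t_j)\;\Pi\big[f_1(t_1)\cdots f_k(t_k)\big]\,\dd t_1\cdots\dd t_k .
\end{equation}
Test against a continuous $g$, and replace $R(z_k)$ by $\psi(\omega)$ with $\psi$ continuous and compactly supported. Insert the Fourier representations of the other resolvents. By \eqref{state} and dominated convergence, we obtain \eqref{rep} with $2\pi r_{z_k}(-t_k)$ replaced by $\int\psi(x)e^{\ii xt_k}\dd x$. Now let $\psi\to(x-z_k)^{-1}$ in $L^2(\R)$. The left side converges by \eqref{CS}. The right side converges by Plancherel's theorem, since $|r_{z_0}|*\dots*|r_{z_{k-1}}|\in L^2(\R)$. This proves \eqref{rep}.

For $k=1$, comparison with \eqref{two} gives
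\[
\int_0^\infty e^{-pt}\varphi\big(g(0)f(-t)\big)\dd t=\int g\,(p-D\Delta)^{-1}f,\qquad p>0 .
\]
Together with stationarity and the trace property, this is condition (a) at speed $D$. In particular, $t\mapsto f(t)$ is continuous in $L^2(\varphi)$.

It remains to prove (b), and by stationarity we may take $t=0$. Insert \eqref{rep} into \eqref{chain}, and use
\[
r_{z_j}(-t_j)\,r_{z_j}(t_{j+1})=\ii\sigma_j\,\mathbf 1(t_jt_{j+1}<0)\,r_{z_j}(t_{j+1}-t_j).
\]
With $\Pi_{i,j}:=\Pi[f_i(t_i)\cdots f_j(t_j)]$, we find
\[
\int_{\R^k}\prod_{j=0}^kr_{z_j}(t_{j+1}-t_j)\Big((\sigma_0+\sigma_k)\Pi_{1,k}+2\sum_{j=1}^{k-1}\sigma_j\mathbf 1(t_jt_{j+1}<0)\,\Pi_{1,j}\Pi_{j+1,k}\Big)\dd t_1\cdots\dd t_k=0 .
\]
As a function of $\Re z_0,\dots,\Re z_{k-1}$, this is the Fourier transform of an integrable function. So the bracket vanishes almost everywhere on the cone where $\sigma_j=\mathrm{sgn}(t_j-t_{j+1})$ for all $j$. These cones cover $\R^k$ up to a null set. With $\varepsilon_j:=\mathrm{sgn}\,t_j$, we conclude that
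\begin{equation}\label{liberation}
(\varepsilon_1-\varepsilon_k)\,\Pi_{1,k}=\sum_{j=1}^{k-1}(\varepsilon_j-\varepsilon_{j+1})\,\Pi_{1,j}\,\Pi_{j+1,k}.
\end{equation}
By continuity, this holds whenever all $t_j\ne0$.

Group together consecutive times of equal sign. Words in negative times generate $\cM_{\le0}$, and words in positive times generate $\cM_{\ge0}$. By linearity and Kaplansky's density theorem, every alternating product of even length $r$ therefore satisfies
\begin{equation}\label{even}
\Pi[Y_1\cdots Y_r]=\sum_{j=1}^{r-1}(-1)^{j-1}\,\Pi[Y_1\cdots Y_j]\,\Pi[Y_{j+1}\cdots Y_r].
\end{equation}
We now prove (b) by induction on $r$. The case $r=1$ is trivial, and for even $r$ we use \eqref{even}. For odd $r\ge3$ and bounded $g$,
\[
\varphi\big(g(0)Y_1\cdots Y_r\big)=\varphi\big((Y_rg(0)Y_1)\,Y_2\cdots Y_{r-1}\big).
\]
Write $Y_rg(0)Y_1=Y^\circ+a(0)$ with $\Pi[Y^\circ]=0$. The two resulting terms involve centered alternating products of lengths $r-1$ and $r-2$. Both vanish by induction. This proves (b) and completes the proof.
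\end{proof}

\section{Proof of Lemma \ref{lem:sce}}\label{sec:sce}

We use the recursive moment estimate of \cite[Section 5]{LX}. The second moment suffices.

We begin with bounds on $\cG$. Let $\mathbf G:=\mathrm{diag}(G(E+L^{-2}z_\alpha))$. The Neumann series gives the deterministic estimates
\begin{equation}\label{neumann}
\cG=\mathbf G+L^{-2}\,\mathbf G\,\mathcal W\,\mathbf G,\qquad\|\mathcal W\|\le C,\qquad\|\mathbf G\|+\|\cG\|\le CL^2,
\end{equation}
where $\mathcal W:=V+L^{-2}V\cG V$. Each diagonal component of $\mathbf G$ satisfies the Ward identity $L^{-2}GG^*=\Im G/\Im z_\alpha$. Hence, on any event where the entries of $\mathbf G$ are bounded by a constant,
\begin{equation}\label{apriori}
\max_{i,j}\|\cG_{ij}\|\le C,\qquad\max_i\sum_j\big(\|\cG_{ij}\|^2+\|\cG_{ji}\|^2\big)\le CL^2 .
\end{equation}
By \eqref{local}, this holds with probability at least $1-N^{-p}$ for every fixed $p$. By a resolvent expansion, it remains true when one pair $H_{ij},H_{ji}$ is changed by $O(n^{-1/4})$.

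We also need smallness on average inside the band. H\"older's inequality for Schatten norms gives
\[
\big\|L^{-2}P_a\mathbf G\mathcal W\mathbf GP_b\big\|_{HS}^2\le C\,\big\|L^{-2}P_a\mathbf G\mathbf G^*P_a\big\|_{HS}\,\big\|L^{-2}P_b\mathbf G^*\mathbf GP_b\big\|_{HS}\prec n+n^2N^{-2c},
\]
by the Ward identity and \eqref{local}. The same bound holds for $\|P_a\mathbf GP_b\|_{HS}^2$. Therefore
\begin{equation}\label{band}
\frac1N\sum_{i,j}s_{ij}\|\cG_{ji}\|^2\prec\frac1n+N^{-2c}.
\end{equation}

Let $\partial_{ij}$ denote differentiation in $H_{ij}$, with $H_{ji}$ treated as a separate variable if $i\ne j$. Then $\partial_{ij}\cG_{kl}=-\cG_{ki}\cG_{jl}$. On the event \eqref{apriori}, the matrices $\cP$ and $\cG_{kl}$ are bounded, together with their first two derivatives. Moreover, \eqref{calP} and Cauchy--Schwarz give
\begin{equation}\label{dP}
\|\partial_{ij}\cP\|\le\frac CN\sum_k\|\cG_{ki}\|\,\|\cG_{jk}\|\le\frac{CL^2}N .
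\end{equation}
The same bounds hold for $\cP^*$.

Put $f_i:=f([i]/L)$. By the definition \eqref{calG} of $\cG$, we can rewrite \eqref{calP} as
\begin{equation}\label{Pnew}
\cP=\frac1N\sum_if_i\Big(\sum_jH_{ij}\cG_{ji}+\sum_js_{ij}\cG_{jj}\cG_{ii}\Big).
\end{equation}
Let $\tr$ be the trace on $\C^{q\times q}$, and insert \eqref{Pnew} for the second factor in $\E\,\tr(\cP^*\cP)$. For $F:=\tr(\cP^*\cG_{ji})$, the cumulant expansion to first order reads
\begin{equation}\label{cumulant}
\E[H_{ij}F]=s_{ij}\,\E[\partial_{ji}F]+\mathbf 1(i\ne j)\,\E[H_{ij}^2]\,\E[\partial_{ij}F]+O(n^{-3/2}).
\end{equation}
To bound the remainder, we used Taylor's formula and the bounded second derivatives for $|H_{ij}|\le n^{-1/4}$. Larger values of $H_{ij}$ and the failure of \eqref{apriori} contribute less than any power of $N$. This follows from the moment condition, the deterministic bounds \eqref{neumann}, and $n\ge N^c$.

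There are four contributions to $\E\,\tr(\cP^*\cP)$.
\begin{enumerate}
\item When $\partial_{ji}$ acts on $\cG_{ji}$, it gives $-\cG_{jj}\cG_{ii}$. This cancels the last sum in \eqref{Pnew} exactly.
\item When $\partial_{ij}$ acts on $\cG_{ji}$, which occurs only for real $H$, it gives $-\cG_{ji}^2$. By \eqref{band}, the total is $O(N^{-c})$ after decreasing $c$.
\item The derivatives of $\cP^*$ contribute $O(L^2/N)$, by \eqref{dP} and $\sum_js_{ij}=1$.
\item There are $O(Nn)$ pairs with $s_{ij}\ne0$. So the remainders in \eqref{cumulant} contribute $O(n^{-1/2})$.
\end{enumerate}
Hence $\E\,\tr(\cP^*\cP)\le C(L^2/N+N^{-c})$. Assumption \ref{ass} implies $N\ge L^{2+\epsilon}$ in every dimension, so this tends to zero. Lemma \ref{lem:sce} is proved. \qed

\end{document}
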